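\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb,hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{recollection}[theorem]{Recollection}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem*{remark*}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Einf}{\mathbb{E}_\infty}
\newcommand{\cO}{\mathcal{O}}
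\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\TP}{\mathrm{TP}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TPb}{\overline{\mathrm{TP}}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Tot}{Tot}

\title{An \'etale comparison theorem for iterated topological Hochschild homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the height $h$ Morava $E$-theory of the torus Tate construction on the $h$-fold iterated topological Hochschild homology of a ring $R$. For semiperfectoid $R$, we identify its perfection with the functions on the tilt of the product of the generic fiber of $R$ with an affinoid in the Lubin--Tate tower. We deduce that its Frobenius fixed points are, locally in the quasisyntomic topology, \'etale cohomology with coefficients in $E$. This extends the \'etale comparison theorem for prismatic cohomology to every height and every prime.
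\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

For a quasiregular semiperfectoid ring $R$, the ring $\pi_0\TP(R;\Z_p)$ is the Nygaard-completed prismatic cohomology of $R$ \cite{BMS,BS}. Its part of chromatic height one has a geometric description. After perfection it gives the functions on the tilt of the generic fiber of $R$, and its Frobenius fixed points compute \'etale cohomology \cite[\S\S8--9]{BS}, \cite{BCM}. The Quillen formal group belongs to the same picture. Manam identified it with a formal group of Drinfeld \cite{Drinfeld} by showing that, over the generic fiber, it is the multiplicative group twisted by the cyclotomic character \cite{Manam}.

To reach higher heights one iterates $\THH$. Let $\T$ be the torus of rank $h$, and let $\Lambda R=R^{\otimes\T}$ be the $h$-fold iterate. Brun, Carlsson, Douglas and Dundas proposed the fixed points of $\Lambda R$ as an approximation to $h$-fold iterated algebraic K-theory \cite{BCD,CDD}, which should raise height by $h$. This expectation has been studied for $\Lambda R$ by Veen, Fang and Zha \cite{Veen,Fang,Zha1,Zha2}, and for K-theory in \cite{Yuan,BSY,CMNN}. That work concerns whether the part of height $h$ vanishes. In this paper we determine which geometric object it describes.

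Let $E$ be the Lubin--Tate spectrum of height $h$ over $\F_{p^h}$, with connective cover $e$, maximal ideal $I$, and periodicity class $u$. Write $(-)^\tau$ for the proper Tate construction of the subgroup $\T[p]$. We consider
\[ \TP_h(R;E)=L_{K(h)}\big((e\otimes\Lambda R)^{\tau}\big)^{h(\T/\T[p])}, \]
the continuous $E$-homology of the rank $h$ analogue of $\TP$. We construct a canonical Frobenius endomorphism $\varphi$ of this $\Einf$-ring, and write $\TC_h(R;E)$ for its fixed points.

On the geometric side, the Lubin--Tate space of height $h$ and infinite level contains a standard open affinoid, whose tilt we denote by $Y$ (Recollection~\ref{tower}). We put
\[ Y_R=Y\times_{\Spd\Z_p}\Spd R. \]
This is the product over $\Q_p$ of that affinoid with the generic fiber of $R$, regarded as a diamond. If $R$ is semiperfectoid, it is an affinoid perfectoid space of characteristic $p$.

\begin{introthm}[Theorem~\ref{perfection}]\label{thmA}
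For a semiperfectoid ring $R$, the completed perfection of $\pi_*(\TP_h(R;E)/I)$ is naturally isomorphic to $\cO(Y_R)[u^{\pm1}]$.
\end{introthm}

Write $C^*(Y_R;E)$ for the \'etale hypercohomology of $Y_R$ with coefficients in $E$.

\begin{introthm}[Theorem~\ref{etale}, Corollary~\ref{sheafification}]\label{thmB}
For a semiperfectoid ring $R$, there is a natural equivalence of $\Einf$-$E$-algebras
\[ \TC_h(R;E)\simeq C^*(Y_R;E). \]
On all quasisyntomic rings, $R\mapsto C^*(Y_R;E)$ is therefore the quasisyntomic sheafification of $\TC_h(-;E)$.
\end{introthm}

For $h=1$, the space $Y$ is the tilt of $\Q_p(\mu_{p^\infty})^\wedge$, and $\TC_1(R;E)$ is $L_{K(1)}(\mathrm{KU}\otimes\TC(R))$. The two theorems are then the results recalled above.

\begin{remark*}
Both theorems are equivariant for the Morava stabilizer group $\G$ (Remark~\ref{equivariance}). The action of $\G$ on the $E$-homology of a ring spectrum records the trivializations of its Quillen formal group. Under the isomorphism of the Lubin--Tate and Drinfeld towers \cite{SW}, the space $Y$ is a $\G$-torsor over the standard affinoid of the $p$-adic upper half space \cite{Fargues}. Thus Drinfeld's tower plays at height $h$ the role that the cyclotomic character plays in \cite{Manam}. The two towers were applied to the $K(h)$-local sphere in \cite{BSSW}.
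\end{remark*}

\begin{remark*}
We do not compute $\TP_h(R;E)$ before perfection, and we do not claim that $\TC_h(-;E)$ is already a sheaf when $h\geq2$. Also, $\TC_h$ uses only the isogeny $p$ of $\T$, so it differs from the higher topological cyclic homology of \cite{CDD}.
\end{remark*}

For $h\geq2$ the spectrum $\Lambda R$ is not even, so the method of \cite{BMS} is unavailable. We rely instead on the following properties, which hold without any hypothesis on $R$.

\begin{introthm}[Proposition~\ref{truncating}, Proposition~\ref{closed}, Corollary~\ref{nil}]\label{thmC}
The functor $\TC_h(-;E)$ on connective $\Einf$-rings depends only on $\pi_0$. On ordinary rings, it inverts surjections whose kernel is nil or $p$-power torsion. For $f,g\in R$, it carries the square formed by $R/fg$, $R/f$, $R/g$ and $R/(f,g)$ to a pullback.
\end{introthm}

This rests on a numerical coincidence. The Frobenius of a torus of rank $h$ multiplies weights by $p^h$, and it raises the coordinate of a formal group of height $h$ to the power $p^h$. The idea of playing connectivity against weight comes from Mathew's proof that $K(1)$-local $\mathrm{TR}$ is truncating \cite{Mathew}.

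Theorem~\ref{thmC} and Andr\'e's lemma reduce Theorem~\ref{thmA} to the group ring of $\Q_p/\Z_p$. There we show that a compatible system of roots of unity is carried to the determinant of $h$ points of the formal group (Theorem~\ref{determinant}). For $h=1$ this is the identification of the Bott class with a prismatic logarithm, which is the main computational input in \cite{Manam}. The way Eilenberg--MacLane spaces enter is parallel to the cyclotomic redshift theorem of \cite{BCSY}.

\subsection*{Organization}
In Section~\ref{sec:tate} we define $\TP_h$ and its Frobenius.

In Section~\ref{sec:perfection} we define the perfection and compute it for spherical Witt vectors.

In Section~\ref{sec:invariance} we prove Theorem~\ref{thmC} and a base change formula.

In Section~\ref{sec:determinant} we treat group rings.

In Section~\ref{sec:comparison} we prove Theorems~\ref{thmA} and~\ref{thmB}.

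\subsection*{Conventions}
We fix a prime $p$ and an integer $h\geq1$, and put $q=p^h$. Let $\Gamma$ be the Honda formal group over $\F_q$ and $E$ its Lubin--Tate spectrum, so that
\[ \pi_*e=W(\F_q)[[u_1,\dots,u_{h-1}]][u],\qquad |u|=2,\qquad I=(p,u_1,\dots,u_{h-1}). \]
We fix a complex orientation $t$ of $e$ with $[p](t)\equiv u^{q-1}t^q$ modulo $I$. We write $L$ for $L_{K(h)}$, which is given on $e$-modules by $M\mapsto M[u^{-1}]^\wedge_I$. Tensor products of $e$-modules are taken over $e$.

If $b$ is a nonzerodivisor in an even $\Einf$-ring $A$, then $b$ is null on $A/b$, and $A/b$ has a unital $A$-bilinear product \cite{Strickland}. We fix such a product on
\[ \kappa=e/p\otimes e/u_1\otimes\dots\otimes e/u_{h-1}. \]
We write $\overline M=M\otimes\kappa$, so that $I$ annihilates $\pi_*\overline M$, and we put $K=\kappa[u^{-1}]$. As we only test maps after tensoring with $\kappa$, we suppress $p$-completions of spectra.

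We write $\T=(S^1)^h$ and $\T_n=\T[p^n]$. Restriction of actions along $p:\T\to\T$ is denoted $p^*$. Rings are commutative, and a semiperfectoid ring is a $p$-adically complete quotient of a perfectoid ring. Categories are $\infty$-categories.

\section{A Tate construction for tori}\label{sec:tate}

\begin{recollection}
For a spectrum $X$ with $\T$-action, $X^\tau$ denotes the geometric fixed points of the associated cofree $\T_1$-spectrum. This functor is exact and lax symmetric monoidal. We regard the residual action of $\T/\T_1$ as an action of $\T$ by means of the isogeny $p$, and put
\[ \TP(X)=(X^\tau)^{h\T}. \]
There is a natural equivariant map $V\to(p^*V)^\tau$.
\end{recollection}

\begin{definition}
A \emph{cyclotomic spectrum} is a bounded below spectrum $X$ with a $\T$-action and an equivariant map $X\to X^\tau$.
\end{definition}

As in \cite[\S II.1, \S IV.2]{NS}, these form a symmetric monoidal stable category, in which uniformly bounded below colimits are computed on underlying spectra. An equivariant map $p^*X\to X$, called a \emph{Frobenius lift}, determines a cyclotomic structure. In particular every bounded below spectrum has a trivial cyclotomic structure. Giving $e$ this structure, we may speak of cyclotomic $e$-modules.

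\begin{construction}\label{loday}
For a spectrum $U$, the identification of $U$ with the geometric fixed points of its norm \cite{HHR} gives a lax symmetric monoidal transformation $U\to(U^{\otimes\T_1})^\tau$. On suspension spectra it is induced by the diagonal. For a connective $\Einf$-ring $R$ we obtain a ring map
\[ R\to(R^{\otimes\T_1})^\tau\to(\Lambda R)^\tau. \]
Since $\Lambda R$ is the free $\Einf$-ring with $\T$-action on $R$, this map makes $\Lambda R$ a cyclotomic $\Einf$-ring. The functor $\Lambda$ preserves tensor products and sifted colimits.

If $R$ is graded by $\N^r$, the same construction applies to the maps
\[ R_w\to(R_w^{\otimes\T_1})^\tau\to((\Lambda R)_{qw})^\tau. \]
Thus the cyclotomic structure map of $\Lambda R$ multiplies weights by $q$.
\end{construction}

\begin{recollection}\label{euler}
Let $\cC$ be the category of bounded below $e$-modules with $\T$-action, and put $A=e^{h\T}$. A character $\chi$ of $\T$ has an Euler class $t_\chi\in\pi_{-2}A$, and we put $x_\chi=ut_\chi$. For the standard characters we write $t_i$ and $x_i$, and we abbreviate $t=t_1$ and $x=x_1$.

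Choose a set $\Sigma$ of characters which contains the standard ones and represents each line in $\F_p^h$ exactly once. Put
\[ \Delta=\prod_{\chi\in\Sigma}t_\chi,\qquad c=|\Sigma|-h. \]
For any $e$-module $X$ with $\T$-action, $X^{h\T}$ is $(t_1,\dots,t_h)$-complete with reduction $X$, and its reduction modulo the classes $[p^n](t_i)$ is $X^{h\T_n}$ \cite[\S7]{MNN}. Moreover $X^\tau=X^{h\T_1}[\Delta^{-1}]$.

It follows that $\TP(X)$ is the completion of $X^{h\T}[\Delta^{-1}]$ at the classes $[p](t_i)$. Modulo $I$, each of these is a unit times $u^{q-1}$. So if we put
\[ T(X)=X^{h\T}[\Delta^{-1}]^\wedge_u, \]
then $\TP$ and $T$ have the same $I$-completion. In particular $\TPb=\overline T$ and $L\TP=LT$.
\end{recollection}

The cyclotomic structure gives a map $X^{h\T}\to\TP(X)$. To extend it to the source $\TP(X)$, we need a substitute for the Nygaard filtration.

\begin{construction}\label{lattice}
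For each $\chi\in\Sigma$ other than the first standard character, let
\[ N_\chi=\cofib\big(t_\chi-yt:\Sigma^{-2}A[y^{\pm1}]\to A[y^{\pm1}]\big), \]
where $A[y^{\pm1}]=\bigoplus_\Z A$. For $X\in\cC$, define
\[ N(X)=X^{h\T}\otimes_A\bigotimes_\chi N_\chi,\qquad \widehat N(X)=N(X)^\wedge_x. \]
On homotopy groups we see that $N_\chi[t^{-1}]=A[t^{-1},t_\chi^{-1}]$, so $N(X)[t^{-1}]=X^{h\T}[\Delta^{-1}]$.

Since $t$ is null on $A/t$, the spectrum $N(X)/t$ is naturally a countable sum of copies of $X^{h\T}/(t_\chi)_{\chi\in\Sigma}$. This last spectrum is obtained from $X$ by coning off $c$ maps of degree $-2$. Hence $N(X)/t$ is $(n-c)$-connective when $X$ is $n$-connective.
\end{construction}

\begin{lemma}\label{complete}
Let $M$ be an $x$-complete $A$-module such that $M/t$ is $n$-connective. Then $M[t^{-1}]$ is $u$-complete, and $\pi_dM\to\pi_dM[t^{-1}]$ is bijective for $d\leq n$.
\end{lemma}
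\begin{proof}
Bounded below $e$-modules are $u$-complete, since $u$ has positive degree. Thus $M/x$, which is an extension of shifts of $M/u$ and $M/t$, is $u$-complete, and so is $M$. The cofiber of $M\to M[t^{-1}]$ is built from the $\Sigma^{2j}M/t$ with $j\geq1$, so it is $(n+2)$-connective.
\end{proof}

The map $N(X)\to\widehat N(X)$ is an equivalence modulo $u$ and modulo $t$. The lemma therefore shows that $\widehat N(X)[t^{-1}]=T(X)$, and that
\begin{equation}\label{lowdegree}
\pi_d(\widehat N(X)\otimes\kappa)=\pi_d\TPb(X)\quad\text{if $X$ is $n$-connective and $d\leq n-c$.}
\end{equation}

Now put $\TP'(X)=(X\otimes e^\tau)^{h\T}$. This is a module over $\TP(e)$, and $A$ acts on it through the ring map $\varphi:A\to\TP(e)$ with $\varphi(t_\chi)=[p](t_\chi)$. Let $\cS$ be the category of exact functors from $\cC$ to spectra, with Day convolution (see the appendix). Its unit is $\mathbf 1=(-)^{h\T}$, and its commutative algebras are the lax symmetric monoidal exact functors.

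\begin{proposition}\label{frobenius}
There is a unique lax symmetric monoidal transformation $\theta:L\TP\to L\TP'$ of functors on $\cC$. There is also an $A$-linear natural transformation
\[ \sigma:\widehat N\otimes\kappa\to\TPb{}' \]
which becomes $\theta\otimes\kappa$ after inverting $t$ and $u$.
\end{proposition}
\begin{proof}
We first construct $\sigma$. In $\pi_*\TPb(e)$ we have $\varphi(t_\chi)=(t_\chi/t)^q\varphi(t)$. Hence $y^i\mapsto(t_\chi/t)^{qi}$ defines a $\varphi$-linear map $N_\chi\to\TPb(e)$. Multiplying these maps with the product of $\kappa$ gives a map $N\otimes\kappa\to\TPb{}'$ which extends the unit map on $\mathbf 1\otimes\kappa$. Its target is $t$-complete as an $A$-module, hence $x$-complete, so it extends to $\widehat N\otimes\kappa$.

By Proposition~\ref{idempotent}, $T$ is an idempotent algebra in $\cS$. Thus the space of algebra maps from $T$ to $F=L\TP'$ is contractible as soon as $F$ is a $T$-module \cite[\S4.8.2]{HA}.

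The class $t\in\pi_*A$ acts on $\TPb{}'$ as a unit times $u^{q-1}$. So inverting $t$ in $\sigma$ gives a map $T\to\overline F$ which extends the unit. Using the product of $\kappa$ again, we find that $\overline F$ is a retract of $T\otimes\overline F$, so it is a $T$-module. The $T$-modules are closed under limits and cofibers, and $F$ is $I$-complete, so $F$ is a $T$-module as well. This gives $\theta$.

Finally, $\theta\otimes\kappa$ and $\sigma$ give two maps from $\overline T$ to the $T$-module $\overline F$. They agree on $\mathbf 1\otimes\kappa$, so they agree.
\end{proof}

\begin{definition}
For a cyclotomic $e$-module $X$, the \emph{Frobenius} is the composite
\[ \varphi:L\TP(X)\xrightarrow{\ \theta\ }L\TP'(X)\to L\TP(X), \]
where the second map is induced by $X\otimes e^\tau\to X^\tau$. It is lax symmetric monoidal in $X$. For a connective $\Einf$-ring $R$ we put
\[ \TP_h(R;E)=L\TP(e\otimes\Lambda R),\qquad \TC_h(R;E)=\TP_h(R;E)^{h\varphi}. \]
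\end{definition}

\section{Perfection}\label{sec:perfection}

\begin{construction}
Let $X$ be a cyclotomic $e$-module and let $V\in\cC$. There is a natural map $X\otimes V\to(X\otimes p^*V)^\tau$, and hence a map $\TP'(X\otimes V)\to\TP(X\otimes p^*V)$. If $X\otimes V$ is $n$-connective and $d\leq n-c$, then composing with $\sigma$ and using \eqref{lowdegree} gives a homomorphism
\[ \phi:\pi_d\TPb(X\otimes V)\to\pi_d\TPb(X\otimes p^*V). \]
It is natural in $X$ and $V$ and compatible with suspension. For $V=e$ it induces $\varphi$ after inverting $u$. By the $A$-linearity of $\sigma$, we have
\begin{equation}\label{semilinear}
\phi(uz)=u\,\phi(z),\qquad \phi(xz)=x^q\phi(z),\qquad \phi(t^jz)=x^{(q-1)j}t^j\phi(z)
\end{equation}
whenever both sides are defined. Since $t$ is invertible on $\TPb$, the last formula shows that $\phi$ is divisible by $x^j$ in degrees $d\leq n-c-2j$.
\end{construction}

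\begin{definition}
For $d\ll0$, we define
\[ P_d(X;V)=\colim_n\pi_d\TPb(X\otimes(p^n)^*V), \]
with transition maps $\phi$. By \eqref{semilinear}, the map $z\mapsto u^{q-2}t^q\phi(t^{-1}z)$ composes with $u$ to $\phi$ in either order. Hence $u:P_{d-2}\to P_d$ is bijective, and we use it to define $P_d$ for all $d$. We put
\[ P_*(X)=P_*(X;e),\qquad H_*(X)=P_*(X;e/x). \]
The \emph{completed perfection} of $X$ is $\cP_*(X)=P_*(X)^\wedge_x[1/x]$, where the completion is the classical one. For a connective $\Einf$-ring $R$ we abbreviate $P_*(e\otimes\Lambda R)$ to $P_*(R)$, and similarly for $H_*$ and $\cP_*$.
\end{definition}

The functor $P_*(X;V)$ is homological in each variable and $2$-periodic. In particular there are exact sequences
\begin{equation}\label{bockstein}
0\to P_d(X)/x\to H_d(X)\to P_{d-1}(X)[x]\to0.
\end{equation}
The group $P_*(X)[1/x]$ is the colimit of $\pi_*(L\TP(X)\otimes\kappa)$ along $\varphi$, and $\varphi$ acts bijectively on $P_*(X)$.

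If $X$ is a ring, the product of $\kappa$ gives a unital product on $P_0(X)[1/x]$. A product of classes of low degree has low degree, so the image of $P_0(X)$ is closed under it, and the product extends continuously to $\cP_0(X)$.

\begin{lemma}\label{colimits}
Put $V_n=(p^n)^*(e/x)$. The map $\sigma$ for $X\otimes V_n$ factors, naturally in $X\in\cC$, through a functor $Q_n(X)$ in the thick subcategory of $\cS$ generated by $X\mapsto\bigoplus_\N\overline X$. Consequently
\[ H_d(X)=\colim_n\pi_dQ_n(X) \]
for connective $X$ and $d\leq-c$, and $H_*$ preserves uniformly bounded below filtered colimits.
\end{lemma}
\begin{proof}
Consider the $\TP(e)$-module structure on the functor $\TPb{}'(-\otimes V_n)$. The ideal $(I,x^{q^{n+1}})$ acts nilpotently on it, and hence so does $\varphi(t)$. So for $j$ large, $\sigma$ factors through
\[ Q_n(X)=N(X\otimes V_n)/t^j\otimes\kappa. \]
This functor has the stated form by Construction~\ref{lattice}.
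\end{proof}

The next lemma is a variant of \cite[Lemma 9.2]{BS}.

\begin{lemma}\label{fixed}
If $P_d(X)$ is $x$-torsionfree, then $\pi_d(L\TP(X)\otimes\kappa)\to\cP_d(X)$ induces isomorphisms on the kernel and the cokernel of $1-\varphi$. In particular, if $H_*(X)=0$ then $L\TP(X)^{h\varphi}=0$.
\end{lemma}
\begin{proof}
We may assume that $d\ll0$. Then $M=\pi_d\TPb(X)$ is derived $x$-complete, and $\phi=x\psi$ for a map $\psi$ with $\psi x=x^q\psi$. Let $\phi$ act on the $j$th term of the tower $\cdots\xrightarrow{x}M\xrightarrow{x}M$ as $x^{(q-1)j}\phi$. It then acts by zero on the kernel and the cokernel of each transition map. Hence $1-\phi$ is a quasi-isomorphism on the cone of each $x^j$. Passing to the derived limit, it is bijective on $M$, and therefore on $P=P_d(X)$.

The map $1-\varphi$ is also bijective on $P^\wedge_x$, where $\varphi$ is topologically nilpotent. Since $P[1/x]/P=P^\wedge_x[1/x]/P^\wedge_x$, it has the same kernel and cokernel on $P[1/x]$ as on $\cP_d(X)$. Finally, these are unchanged by passing from $M[1/x]$ to its colimit $P[1/x]$ along $\varphi$.

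If $H_*(X)=0$, then $x$ is invertible on $P_*(X)$ by \eqref{bockstein}, so $\cP_*(X)=0$. Thus the $I$-complete module $L\TP(X)^{h\varphi}$ vanishes modulo $I$.
\end{proof}

\begin{example}[Spherical Witt vectors]\label{witt}
Let $S$ be a perfect $\F_p$-algebra, and let $\Sph_S$ be its spherical Witt vectors \cite[Example 5.2.7]{Ell2}. Since $\mathrm{HH}(S/\F_p)=S$, the collapse map $\Lambda\Sph_S\to\Sph_S$ is a $p$-adic equivalence. It is equivariant for the trivial action on the target. Recollection~\ref{euler} then gives
\[ \pi_*\TPb(e\otimes\Lambda\Sph_S)=\cA_S^+[t^{\pm1}],\qquad \cA_S^+=(S\otimes\F_q)[y_2,\dots,y_h][\ell^{-1}][[x]]. \]
Here $y_i=x_i/x$, and $\ell$ is the product of the nonzero $\F_p$-linear combinations of $1,y_2,\dots,y_h$. Put $\cA_S=\cA_S^+[1/x]$.

We claim that $\varphi$ acts on $\cA_S$ as the $q$th power map. It is a ring map, it is continuous by \eqref{semilinear}, and it has this form on $\F_q$ and on the $x_\chi$. It remains to consider the map $S\to\cA_S^+$ that it induces. As $S$ is perfect, we may check this modulo $x$, and then in the larger ring $\pi_0(S\otimes\F_q)^\tau$. There Construction~\ref{loday} sends $s$ to the image of $s^{\otimes\T_1}$, which is $s^q$.

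Let $\m$ be the ideal $(x^{1/p^\infty})$ in the perfection of $\cA^+_{\F_p}$. The group $\pi_{-2j}$ above is $u^{-j}x^j\cA_S^+$, so $P_0(\Sph_S)$ is the ideal $(x^{1/p^\infty})$ in the perfection of $\cA_S^+$. Hence
\[ H_0(\Sph_S)=S\otimes_{\F_p}\m/x\m,\qquad H_1(\Sph_S)=0. \]
We let $Y$ be the affinoid perfectoid space attached to the completed perfection of $(\cA_{\F_p},\cA^+_{\F_p})$. Thus $\cP_0(\Sph)=\cO(Y)$.
\end{example}

\begin{lemma}\label{trivial}
Let $Z$ be a bounded below $e$-module with trivial cyclotomic structure. There is a natural map $\pi_*(Z\otimes K)\otimes_{\F_q}\m\to P_*(Z)$, and it induces an isomorphism
\[ \pi_*(Z\otimes K)\otimes_{\F_q}\m/x\m\cong H_*(Z). \]
\end{lemma}
\begin{proof}
Suppose first that $Z$ is perfect. Then $\pi_*\TPb(Z)[u^{-1}]=\pi_*(Z\otimes K)\otimes_{\F_q}\cA_{\F_p}$, with $\varphi$ acting on the second factor. For $d\ll0$, the $\cA^+_{\F_p}$-module $\pi_d\TPb(Z)$ is finitely generated, and $\phi^s$ is divisible by $x^s$ on it. So the iterates of $\varphi$ tend to zero on its image.

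We thus obtain a map of homological functors $P_*(Z)\to\pi_*(Z\otimes K)\otimes\m$. It is an isomorphism for $Z=e$, hence for all perfect $Z$. The general case follows from Lemma~\ref{colimits}.
\end{proof}

\section{Invariance properties}\label{sec:invariance}

We say that a cyclotomic spectrum $X$ is \emph{negligible} if $H_*(X\otimes X')=0$ for every cyclotomic $e$-module $X'$. By Lemma~\ref{colimits}, negligible objects form a tensor ideal closed under uniformly bounded below colimits. We state the results of this section for $H_*$; by Lemma~\ref{fixed} they imply Theorem~\ref{thmC}.

\begin{lemma}\label{graded}
Let $X=\bigoplus_{m\geq1}X_m$ be a cyclotomic spectrum such that $X_m$ is $m$-connective and the structure map on $X_m$ factors equivariantly through $X_{qm}^\tau$. Then $X$ is negligible.
\end{lemma}
\begin{proof}
The hypotheses are preserved by tensoring with a connective cyclotomic $e$-module. So we may assume that $X$ is an $e$-module, and must show that $H_d(X)=0$ for $d\leq-c$. Note that $x^{2q^n}$ annihilates $\pi_*\TPb(X\otimes V_n)$.

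Let $z\in\pi_d\TPb(X\otimes V_n)$. For $M$ large, the summand $\bigoplus_{m>M}X_m$ is so highly connective that $\phi$ is divisible by $x^{2q^{n+1}}$ on it, and hence zero. We may therefore assume that $z$ comes from a single $X_m$.

The summand $X_{mq^s}$ is $q^s$-connective. By \eqref{semilinear} and induction on $s$, we have $\phi^s(z)=x^{a_s}z_s$ for some $z_s\in\pi_d\TPb(X_{mq^s}\otimes V_{n+s})$, where
\[ a_0=0,\qquad a_{s+1}=qa_s+\lfloor q^s/2\rfloor. \]
The ratio $a_s/q^s$ tends to infinity. So $a_s\geq2q^{n+s}$ for large $s$, and then $\phi^s(z)=0$.
\end{proof}

\begin{proposition}\label{truncating}
For a connective $\Einf$-ring $R$, the cofiber of $\Lambda R\to\Lambda\pi_0R$ is negligible.
\end{proposition}
\begin{proof}
Let $F$ be the free $\Einf$-ring on a $1$-connective spectrum $U$, graded with $U$ in weight one. Then $\Lambda F$ is free on $\T_+\otimes U$, so its part of weight $m$ is $m$-connective. By Lemma~\ref{graded}, $\Sph\to\Lambda F$ has negligible cofiber.

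For any map $F\to R$, the pushout $R'=R\otimes_F\Sph$ is the geometric realization of the $R$-algebras $R\otimes F^{\otimes n}$. Hence $\Lambda R\to\Lambda R'$ has negligible cofiber. Killing homotopy groups one at a time exhibits $R\to\pi_0R$ as a sequential colimit of maps of this form.
\end{proof}

\begin{proposition}\label{closed}
For elements $f$ and $g$ of a ring $R$, the fiber of
\[ \Lambda(R/fg)\to\Lambda(R/f)\times_{\Lambda(R/(f,g))}\Lambda(R/g) \]
is negligible.
\end{proposition}
\begin{proof}
Consider first the square of pointed monoid algebras formed by $\Pi=\Sph[z_1,z_2]/(z_1z_2)$, $\Sph[z_1]$, $\Sph[z_2]$ and $\Sph$, graded by $\N^2$. After applying $\Lambda$, its total fiber $X$ is the sum of the $(\Lambda\Pi)_{(a,b)}$ with $a,b\geq1$.

We claim that $(\Lambda\Pi)_{(a,b)}$ is $\min(a,b)$-connective. It suffices to check this for $\Z\otimes\Lambda\Pi$, which is the tensor of $\T$ with $\Pi_0=\Z[z_1,z_2]/(z_1z_2)$ in animated rings. Its augmentation to $\Pi_0$ has $1$-connective fiber. The adic filtration therefore converges \cite{Quillen}, and its graded pieces are
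\[ \mathrm{LSym}^j_{\Pi_0}\big(L_{\Pi_0/\Z}\otimes\widetilde C_*(\T)\big). \]
The $j$th piece is $j$-connective. The cotangent complex has generators in weights $(1,0)$, $(0,1)$ and $(1,1)$, so the $j$th piece is built from free $\Pi_0$-modules on generators of weight at most $(j,j)$. Since $\Pi_0$ is supported on the two axes, this piece vanishes in weight $(a,b)$ when $\min(a,b)>j$. This proves the claim.

Lemma~\ref{graded}, applied with $m=\min(a,b)$, now shows that $X$ is negligible. Send $z_1$ and $z_2$ to $f$ and $g$. By the bar construction, $X\otimes_{\Lambda\Sph[z_1,z_2]}\Lambda R$ is negligible. This is the assertion for the derived quotients of $R$, and Proposition~\ref{truncating} lets us replace them by ordinary quotients.
\end{proof}

\begin{corollary}\label{nil}
On rings, the functor $H_*$ vanishes on $\F_p$-algebras. It inverts surjections with nil kernel, $p$-adic completion, and the map $R\to R/R[p^\infty]$.
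\end{corollary}
\begin{proof}
Let $R$ be an $\F_p$-algebra. Iterating the trace from K-theory to $\TC^-$ gives a ring map from the $h$-fold iterated K-theory of $\F_p$ to $(\Lambda R)^{h\T}$. K-theory raises the height of an $\Einf$-ring by at most one \cite{CMNN}, so the source is $K(h)$-acyclic, and $\TP_h(R;E)=0$. Thus a power of $x$ annihilates the unit of $\pi_*\TPb(e\otimes\Lambda R)$, and hence all of it. As $\phi^s$ is divisible by $x^s$ in low degrees, we get $P_*(R)=0$.

If $f^2=0$, then Proposition~\ref{closed} with $g=f$ shows that $H_*(R)=H_*(R/f)$. If $pf=0$, the same conclusion follows with $g=p$. Every surjection with nil or $p$-power torsion kernel is a transfinite composite of maps of these two kinds.

Finally, $H_*$ is insensitive to derived $p$-completion, and the classical completion is the quotient of $\pi_0$ of the derived completion by a square-zero ideal \cite[Tag 0G3G]{Stacks}.
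\end{proof}

Let $R$ be a $W(S)$-algebra, with $S$ perfect. By Example~\ref{witt}, $\Lambda R$ is equivariantly a module over $\Sph_S$ with trivial action. The map $\sigma$ is natural for equivariant maps, so $\phi$ is semilinear for the $q$th power map of $S$. Hence $H_*(R)$ is an $S$-module.

For $\varpi\in S$, we say that an $S$-algebra $S'$ is \emph{$\varpi$-flat} if $\mathrm{Tor}^S_i(-,S')$ vanishes on $\varpi$-power torsion modules for $i>0$.

\begin{proposition}\label{basechange}
Suppose that $\varpi$ maps to zero in $R/p$. Then $H_*(R)$ is $\varpi$-power torsion. If $S'$ is a perfect and $\varpi$-flat $S$-algebra, then
\[ H_*(R)\otimes_SS'\cong H_*(R\otimes_{W(S)}W(S')). \]
\end{proposition}
\begin{proof}
Put $X=e\otimes\Lambda R$. By Proposition~\ref{truncating}, the right side is $H_*(X')$ for $X'=X\otimes_{\Sph_S}\Sph_{S'}$. The description of $Q_n$ in Lemma~\ref{colimits} shows that
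\[ Q_n(X')=Q_n(X)\otimes_{\Sph_S}\Sph_{S'}. \]
It also shows that $Q_n(X)$ is bounded below, and that its homotopy groups are $S$-modules with a finite filtration by $R/p$-modules. These groups are therefore $\varpi$-power torsion, and $\pi_*Q_n(X')=\pi_*Q_n(X)\otimes_SS'$. We conclude by passing to the colimit over $n$.
\end{proof}

\section{Group rings and the determinant}\label{sec:determinant}

Let $M$ be an abelian group. Then $\Lambda\Sph[M]$ is the group ring of $\Omega^\infty C_*(\T;M)$. Poincar\'e duality identifies this equivariantly as
\[ \Lambda\Sph[M]=\Sph[\Map(\T,\B^hM)]. \]
By Construction~\ref{loday}, the cyclotomic structure comes from the Frobenius lift which sends a point of $\T$ to the sum of its preimages under $p$. This is the transfer on chains, so on the mapping space it is precomposition with $p$. The inclusion of the constant maps is therefore a map of cyclotomic rings
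\[ \iota:\Sph[\B^hM]\to\Lambda\Sph[M], \]
where the source has the trivial structure.

\begin{proposition}\label{constant}
If $M$ is $p$-power torsion, then $\iota$ has negligible cofiber.
\end{proposition}
\begin{proof}
By passing to filtered colimits we may assume that $p^nM=0$. Let $\psi$ be the Frobenius lift on the equivariant complex $C=C^*(\T;M)[h]$. It acts on $H^i(\T;M)$ by $p^i$, so $\psi^n$ is zero on the homotopy groups of $C/M[h]$. These lie in $h$ consecutive degrees, so $\psi^{nh}$ is equivariantly null on $C/M[h]$.

Thus $\psi^{nh}=\iota\rho$ for an equivariant map $\rho:(p^{nh})^*C\to M[h]$. The composite $\rho\iota$ is the identity, as it is so on $\pi_h$. The map $\phi$ is natural in the coefficients $V$. It follows that, after tensoring with any cyclotomic $e$-module, $\phi^{nh}$ annihilates the kernel and the cokernel of $\iota$ at each stage of the colimit defining $H_*$.
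\end{proof}

From now on we put $M=\Z[1/p]/\Z$, and we identify $\Z/p^n$ with $M[p^n]$.

\begin{recollection}[\cite{RW}, {\cite[\S\S2--3]{HL}}]\label{alternating}
Let $c_n:\B\T_n\to\B^h(\Z/p^n)$ classify the cup product of the $h$ standard classes of degree one. The completed $E$-homology of $\B^h(\Z/p^n)$ is even and free. The map $c_n$ identifies the spectrum of its degree zero part with the group scheme of alternating $h$-linear maps
\[ \Gamma^{\mathrm{univ}}[p^n]^h\to\G_m, \]
where $\Gamma^{\mathrm{univ}}$ is the universal deformation of $\Gamma$. This group scheme is \'etale and geometrically cyclic of order $p^n$, and the transition maps are surjective.

The $q$-Frobenius of $\Gamma$ is multiplication by $p$, which acts on $h$-linear maps by $q$. So the inverse limit of these group schemes is the constant group $\Z_p$. We fix a generator $(\delta_n)$. Then $K_1(\B^hM)=0$ and
\[ K_0(\B^hM)=C(\Z_p,\F_q), \]
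the ring of continuous functions.

The monomials $x^\alpha=\prod x_i^{\alpha_i}$ with $\alpha_i<q^n$ form a basis of $K^0(\B\T_n)$. Let $b_\alpha$ be the dual basis. The description above says that $\sum_\alpha c_{n*}(b_\alpha)\,x^\alpha$ is the function $a\mapsto\delta_n(x_1,\dots,x_h)^a$. The relation $c_n\circ p=p\,c_{n+1}$ gives $\delta_n(p\xi)=\delta_{n+1}(\xi)^p$.
\end{recollection}

\begin{recollection}[{\cite[\S2]{Weinstein}, \cite[\S6]{SW}}]\label{tower}
Let $\cM$ be the perfectoid space over $W(\F_q)[1/p]$ which classifies deformations of $\Gamma$ together with a basis $(\xi_{1,n})_n,\dots,(\xi_{h,n})_n$ of the Tate module. Its tilt carries functions $x_i$, characterized by $(x_i^{1/q^m})^\sharp=\lim_n\xi_{i,n+m}^{q^n}$. They identify $\cM^\flat$ with the locus in the perfected open polydisc over $\F_q$ on which $x_1,\dots,x_h$ are $\Z_p$-linearly independent for the group law $\Gamma$. (The references work over $\overline\F_p$, and the statement descends to $\F_q$.)

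The space $Y$ of Example~\ref{witt} is the open subspace on which the $|x_\chi|$, for $\chi\in\Sigma$, are all equal. In particular $Y$ has a preferred untilt over $\Q_p$.

By Recollection~\ref{alternating}, the elements $\delta_n(\xi_{1,n},\dots,\xi_{h,n})$ form a compatible system of primitive $p^n$th roots of unity on $\cM$. They define an element $\delta\in\cO^+(Y)$. Modulo a pseudo-uniformizer which divides $I$, we have $\delta^{1/p^n}\equiv\delta_n(x_1,\dots,x_h)^{1/q^n}$. Hence
\begin{equation}\label{delta}
\delta=\lim_n\delta_n(x_1,\dots,x_h)^{p^n/q^n}.
\end{equation}
\end{recollection}

Let $S_0=\F_p[\epsilon^{\pm1/p^\infty}]$ be the group ring of $\Z[1/p]$ over $\F_p$. Then $\Sph_{S_0}$ is the $p$-completion of $\Sph[\Z[1/p]]$, so we have a multiplicative map $S_0\to\cP_0(\Z[M])$.

\begin{theorem}\label{determinant}
We have $H_1(\Z[M])=0$ and $H_0(\Z[M])=P_0(\Z[M])/x=C(\Z_p,\m/x\m)$. The resulting isomorphism
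\[ \cP_0(\Z[M])\cong C(\Z_p,\cO(Y)) \]
is multiplicative, and carries $\epsilon^r$ to the function $a\mapsto\delta^{ar}$.
\end{theorem}
\begin{proof}
By Proposition~\ref{truncating} we may work with $X=e\otimes\Lambda\Sph[M]$. The first assertions follow from Proposition~\ref{constant}, Lemma~\ref{trivial} and Recollection~\ref{alternating}. The isomorphism is multiplicative because $\iota$ is. It remains to find the image of $\epsilon$. We do so by restricting to $\T_n$. Put $r_n=q^n/p^n$.

\emph{Step 1: the restriction of $\epsilon^{r_n}$.} The collapse map $\Map(\T,\B^h\Z[1/p])\to\Z[1/p]$ is integration over $\T$. So the restriction of $\epsilon^r$ to $\T_n$ is represented by any $\T_n$-fixed point with integral $r$. The fixed points are the maps out of $\T/\T_n$. If $\omega$ is the orientation class of $\T/\T_n$, then $p^{-n}\omega$ has integral $r_n$ over $\T$.

Modulo $\Z$, the class $p^{-n}\omega$ is the pullback of $c_n$ along $\T/\T_n\to\B\T_n$, for the appropriate orientation of $\T$. Put $Z=e\otimes\Sph[\B\T_n]$ with the trivial cyclotomic structure, and let $\tau\in\pi_0Z^{h\T_n}$ be the tautological class. We have shown that
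\[ \epsilon^{r_n}=\iota\,c_{n*}(\tau)\quad\text{in }\pi_0X^{h\T_n}. \]

\emph{Step 2: the class $\tau$.} Put $D_n=e^{\T/\T_n}$. This is the Koszul complex on the classes $[p^n](t_i)$, and it satisfies $(Z\otimes D_n)^{h\T}=Z^{h\T_n}$ and $p^*D_n=D_{n+1}$. It lies in the thick subcategory generated by $e$, and $x$ acts nilpotently on $P_*(-;D_n)$. So a map which induces an isomorphism on $H_*$ also does so on $P_*(-;D_n)$.

The classes $x^\alpha\in e^0(\B\T_n)$ define a map $Z\to\bigoplus_\alpha e$ which is an equivalence after tensoring with $K$. By Lemma~\ref{trivial} it induces an isomorphism on $P_*(-;D_n)$. It carries $\tau$ to $(x^\alpha)_\alpha$. Fix $j$ with $2j\geq c+h+2$. It follows that the class of $t^j\tau$ in $P_{-2j}(Z;D_n)\cong P_0(Z;D_n)$ is the image of
\[ \sum_\alpha b_\alpha\otimes x^jx^\alpha\in K_0(\B\T_n)\otimes\m. \]
By Step 1, the elements $x^j\epsilon^{r_n}$ and $x^j\sum_\alpha c_{n*}(b_\alpha)x^\alpha$ of $P_0(X)$ therefore have the same image in $P_0(X;D_n)$.

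\emph{Step 3: the kernel of $P_0(X)\to P_0(X;D_n)$.} The $A$-module $\overline A/u^{q^m-1}$ has a unital product, and the classes $[p^m](t_i)$ vanish in it. So its unit extends over the Koszul complex on these classes. Consequently the map $\TPb(X)\to\TPb(X)/u^{q^m-1}$ factors through $\TPb(X\otimes D_m)$. Taking $m=n+s$ at the $s$th stage of the colimit, we see that the kernel lies in $x^{q^n-1}P_0(X)$.

We conclude that the image of $\epsilon^{r_n}$ is congruent to the function $a\mapsto\delta_n(x_1,\dots,x_h)^a$ modulo $x^{q^n-1-j}$. Take $r_n$th roots in the perfect ring $C(\Z_p,\cO(Y))$. Since $(q^n-1-j)/r_n$ tends to infinity, formula \eqref{delta} shows that $\epsilon$ maps to $a\mapsto\delta^a$.
\end{proof}

\section{The comparison theorem}\label{sec:comparison}

We will show that $H_0(R)$ and its geometric counterpart are the same quotient of the module computed in Example~\ref{witt}. This is a condition rather than an extra structure, so it can be checked after a flat extension.

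\begin{recollection}\label{geometry}
For a ring $R$, the v-sheaf $\Spd R$ classifies untilts $U^\sharp$ with a map $R\to\cO^+(U^\sharp)$. We form $Y_R=Y\times_{\Spd\Z_p}\Spd R$ using the untilt of Recollection~\ref{tower}. For a perfect ring $S$, the space $Y_{W(S)}$ is affinoid perfectoid, and its ring of functions is the completed perfection of $\cA_S$.

If $R$ is a quotient of $W(S)$, then $Y_R$ is Zariski closed in the untilt of $Y_{W(S)}$. It is thus affinoid perfectoid, and restriction to it is surjective on topologically nilpotent functions \cite[Theorem 7.4, Remark 7.5]{BS}. So
\[ G(R)=\cO^{\circ\circ}(Y_R)/x\,\cO^{\circ\circ}(Y_R) \]
is a quotient of $G(W(S))=S\otimes\m/x\m$.

For a perfect $\cO^+(Y)$-algebra $B$, the topologically nilpotent elements of $B^\wedge_x[1/x]$, taken modulo $x$, form the module $B\otimes_{\cO^+(Y)}\m/x\m$. Applying this to $B=\cO^+(Y_R)\otimes_SS'$, for a perfect $S$-algebra $S'$, gives
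\[ G(R\otimes_{W(S)}W(S'))=G(R)\otimes_SS'. \]
\end{recollection}

We call a surjection $W(S)\to R$ \emph{good} if $H_1(R)=0$ and the image of
\[ S\otimes\m/x\m\to H_0(R)\times G(R) \]
projects isomorphically onto both factors.

\begin{lemma}\label{good}
Let $W(S)\to R$ be surjective, and suppose that $\varpi\in S$ maps to zero in $R/p$. Let $S'$ be a perfect $\varpi$-flat $S$-algebra. If $W(S)\to R$ is good, then so is its base change to $W(S')$. The converse holds if $S/\varpi\to S'/\varpi$ is faithfully flat.
\end{lemma}
\begin{proof}
The function $\varpi$ is topologically nilpotent on $Y_R$, so $G(R)$ is $\varpi$-power torsion. So is $H_*(R)$, by Proposition~\ref{basechange}. On such modules $-\otimes_SS'$ is exact, and under the last hypothesis it is faithful. Both $H_*$ and $G$ commute with this base change, and hence so does the image in the definition.
\end{proof}

\begin{proposition}\label{allgood}
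If $R$ is a quotient of a perfectoid ring $R_0$, then $W(R_0^\flat)\to R$ is good.
\end{proposition}
\begin{proof}
\emph{Step 1: the surjection $W(S_0)\to\Z_p^{\mathrm{cyc}}$.} In $\Z[M]$, put $f=\Phi_p(\epsilon^{1/p})$ and $g=\epsilon^{1/p}-1$. Then $fg=0$, and $\Z[M]/(f,g)$ is an $\F_p$-algebra. By Proposition~\ref{closed} and Corollary~\ref{nil},
\[ H_*(\Z[M])=H_*(\Z_p^{\mathrm{cyc}})\times H_*(\Z[M/M[p]]). \]
By \eqref{bockstein} and Theorem~\ref{determinant}, both factors have $H_1=0$ and $H_0=P_0/x$. So we get a corresponding decomposition of the ring $\cP_0(\Z[M])=C(\Z_p,\cO(Y))$.

The second projection is induced by multiplication by $p$ on $M$, so it is restriction to $p\Z_p$. The first is therefore restriction to $\Z_p^\times$. Thus
\[ H_0(\Z_p^{\mathrm{cyc}})=C(\Z_p^\times,\m/x\m), \]
and $\epsilon^r\otimes w\in S_0\otimes\m/x\m$ maps to the function $a\mapsto\delta^{ar}w$.

On the other side, $Y_{\Z_p^{\mathrm{cyc}}}$ classifies compatible systems of primitive $p$-power roots of unity on the untilt of $Y$. These are the systems $\delta^a$ with $a\in\Z_p^\times$. So $G(\Z_p^{\mathrm{cyc}})$ is the same module, with the same map from $S_0\otimes\m/x\m$. That map is surjective by Recollection~\ref{geometry}.

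\emph{Step 2: $R=R_0$ is a $p$-torsionfree perfectoid $\Z_p^{\mathrm{cyc}}$-algebra.} Put $S=R^\flat$ and $\varpi=(\epsilon^{1/p}-1)^{p-1}$. Then $R=\Z_p^{\mathrm{cyc}}\otimes_{W(S_0)}W(S)$. The ring $S$ is $\varpi$-complete and $\varpi$-torsionfree. It is thus flat over the localization of $S_0$ at $\epsilon=1$, which is a valuation ring. Now apply Lemma~\ref{good} and Step 1.

\emph{Step 3: $R_0$ is absolutely integrally closed.} Then $R_0$ is a $\Z_p^{\mathrm{cyc}}$-algebra, and each element $f$ of the kernel of $R_0\to R$ has compatible $p$-power roots. The $p$-adic completion $R_1$ of the quotient of $R_0$ by all the $f^{1/p^n}$ is perfectoid \cite[proof of Theorem 7.4]{BS}. So is $R_2=R_1/R_1[p^\infty]$ \cite[\S2.1.3]{CS}.

The map $R\to R_2$ induces an isomorphism on $H_*$ by Corollary~\ref{nil}, and $Y_R=Y_{R_2}$. Since $R_0^\flat\to R_2^\flat$ is surjective, we conclude by Step 2.

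\emph{Step 4: the general case.} By Andr\'e's lemma \cite[Theorem 7.14]{BS}, there is a $p$-completely faithfully flat map from $R_0$ to an absolutely integrally closed perfectoid ring $R_0'$. Let $\varpi$ generate the kernel of $R_0^\flat\to R_0/p$.

We have $R_0'=R_0\otimes^L_{W(R_0^\flat)}W(R_0'^\flat)$. So on $R_0/p$-modules, the derived base changes along $R_0^\flat\to R_0'^\flat$ and along $R_0\to R_0'$ agree. Hence $R_0'^\flat$ is $\varpi$-flat, and faithfully flat modulo $\varpi$. We conclude by Step 3 and the converse in Lemma~\ref{good}.
\end{proof}

\begin{theorem}\label{perfection}
Let $R$ be semiperfectoid. Then $P_*(R)$ is $x$-torsionfree, $\cP_1(R)=0$, and there is a natural isomorphism of Banach $\cA_{R^\flat}$-algebras
\[ \cP_0(R)\cong\cO(Y_R) \]
which carries $\varphi$ to the $q$th power map.
\end{theorem}
\begin{proof}
Put $S=R^\flat$. A generator of the kernel of $W(R_0^\flat)\to R_0$, for a perfectoid ring $R_0$ mapping to $R$, cuts out a perfectoid quotient of $W(S)$ with tilt $S$ which surjects onto $R$. So $W(S)\to R$ is good by Proposition~\ref{allgood}.

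By \eqref{bockstein}, it follows that $x$ is injective on $P_0(R)$ and bijective on $P_1(R)$. It also follows that $P_0(R)/x$ and $\cO^{\circ\circ}(Y_R)/x$ are the same quotient of $S\otimes\m/x\m$. The Frobenius is bijective on $P_0(R)$, on $\cO^{\circ\circ}(Y_R)$ and on $S\otimes\m$, so the same holds modulo $x^{q^n}$ for every $n$.

Passing to the limit gives the isomorphism. It is compatible with the maps from the perfection of $\cA_S$, whose image is dense. It is therefore natural, multiplicative, and compatible with Frobenius.
\end{proof}

For a profinite set $\Pi=\lim\Pi_i$, write $C(\Pi,E)=L\colim E^{\Pi_i}$. We define $C^*(-;E)$ to be the v-hypersheaf whose value on a strictly totally disconnected perfectoid space $U$ is $C(\pi_0U,E)$. For every small v-sheaf $U$ there is then a spectral sequence
\[ H^*(U;\F_q)[u^{\pm1}]\Longrightarrow\pi_*(C^*(U;E)\otimes\kappa). \]

\begin{theorem}\label{etale}
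For semiperfectoid $R$, there is a natural equivalence of $\Einf$-$E$-algebras $\TC_h(R;E)\simeq C^*(Y_R;E)$.
\end{theorem}
\begin{proof}
Put $S=R^\flat$. Let $\cA^0$ be obtained from $\cA_S$ by adjoining a root of $z^q-z=a$ for every element $a$, and repeating countably often. Let $\cA^\bullet$ be the \v Cech conerve of $\cA_S\to\cA^0$. It is functorial in $R$ and has two properties.

First, $1-\varphi$ is surjective on each $\cA^n$, where $\varphi$ is the $q$th power map. This is clear for $n=0$, and it implies that each $\cA^n$ is a filtered colimit of finite products of copies of $\cA^0$. Second, each $\cA^n$ is a filtered union of modules with Frobenius which are iterated extensions of $\cA_S$. This follows from the formula $\varphi(z^i)=(z+a)^i$.

By Example~\ref{witt}, the ring $\TP_h(\Sph_S;E)$ is even, and its $\pi_0$ is $I$-adically complete with reduction $\cA_S$ \cite[\S8]{HS}. Finite \'etale $\cA_S$-algebras thus lift uniquely to finite \'etale algebras over it \cite[Theorem 7.5.0.6]{HA}, and $\varphi$ extends uniquely to a lift of their $q$th power map. Lift $\cA^\bullet$ in this way, taking $K(h)$-local filtered colimits, and base change to $\TP_h(R;E)$. We obtain a cosimplicial $\Einf$-ring $\cT^\bullet$ with Frobenius, such that
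\[ \pi_*\overline{\cT}{}^\bullet=\pi_*(\TP_h(R;E)\otimes\kappa)\otimes_{\cA_S}\cA^\bullet. \]
Faithfully flat descent on these homotopy groups gives $\TP_h(R;E)=\Tot\cT^\bullet$. Hence $\TC_h(R;E)=\Tot(\cT^\bullet)^{h\varphi}$.

By Lemma~\ref{fixed}, Theorem~\ref{perfection} and the second property, $1-\varphi$ has the same kernel and cokernel on $\pi_*\overline{\cT}{}^n$ as on $(\cO(Y_R)\otimes_{\cA_S}\cA^n)[u^{\pm1}]$. The same argument for $\Sph_S$, together with the first property, shows that $1-\varphi$ is surjective on $\cO(Y_{W(S)})\otimes_{\cA_S}\cA^n$. It is therefore surjective on the quotient $\cO(Y_R)\otimes_{\cA_S}\cA^n$.

Let $Y^\bullet$ be the \v Cech nerve of the pro-\'etale cover of $Y_R$ defined by $\cA^0$. By the Artin--Schreier sequence, each $Y^n$ has no higher $\F_q$-cohomology, and
\[ \pi_*\big((\cT^n)^{h\varphi}\otimes\kappa\big)=C(\pi_0Y^n,\F_q)[u^{\pm1}]. \]
Maps from $C(\Pi,E)$ to an even $K(h)$-local $\Einf$-$E$-algebra form a discrete space, determined by the idempotents of its $\pi_0/I$. So $(\cT^\bullet)^{h\varphi}\simeq C(\pi_0Y^\bullet,E)$, naturally in $R$. By the acyclicity of the $Y^n$, this is also $C^*(Y^\bullet;E)$, whose totalization is $C^*(Y_R;E)$.
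\end{proof}

\begin{corollary}\label{sheafification}
On quasisyntomic rings there is a natural map $\TC_h(R;E)\to C^*(Y_R;E)$, which exhibits the target as the quasisyntomic sheafification of the source.
\end{corollary}
\begin{proof}
A quasisyntomic cover of $R$ induces a v-cover of $Y_R$, so the target is a sheaf. Quasisyntomic sheaves are right Kan extended from quasiregular semiperfectoid rings \cite[\S4.4]{BMS}. On these rings the two functors agree by Theorem~\ref{etale}.
\end{proof}

\begin{remark}\label{equivariance}
The group $\G$ acts on $\TP_h(R;E)$, and it commutes with $\varphi$ by the uniqueness in Proposition~\ref{frobenius}. For $g\in\G$, the module $g_*\kappa$ has a unital product and its homotopy is killed by $I$. So its unit extends to a map $\kappa\to g_*\kappa$, which is an equivalence.

Thus $g$ acts continuously on $\cP_0(R)$. This action agrees with the action on $\cO(Y_R)$, because the two agree on the dense image of the perfection of $\cA_{R^\flat}$. The cosimplicial objects in the proof of Theorem~\ref{etale} are equivariant, and the equivalence between them is determined by idempotents. So that equivalence is $\G$-equivariant as well.
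\end{remark}

\begin{question}
For which quasisyntomic rings is the map of Corollary~\ref{sheafification} already an equivalence? We expect that it is not for $R=\Z_p\langle z^{\pm1}\rangle$ when $h\geq2$, because the map $\iota$ then involves the large algebra $K_*(\B^h\Z)$.
\end{question}

\appendix
\section{Idempotence of the completed Tate functor}

We regard $\cC$ as small by passing to a larger universe. Then $\cS=\mathrm{Ind}(\cC^{\mathrm{op}})$ is symmetric monoidal, with the corepresentable functors multiplying as in $\cC$, and its commutative algebras are the lax symmetric monoidal exact functors \cite[\S2.2.6, \S4.8.1]{HA}, \cite{Nikolaus}. Limits and colimits in $\cS$ are computed objectwise. The unit $\mathbf 1$ has endomorphism ring $A$ and is $x$-complete.

The following lemma adapts the argument of Clausen and Scholze that solid tensor products preserve completeness; see \cite[\S2.12]{Mann}.

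\begin{lemma}\label{solid}
Let $F=(\bigoplus_\N\mathbf 1)^\wedge_x$. Then $F\otimes F$ is $x$-complete.
\end{lemma}
\begin{proof}
For a countable set $J$, consider the functions $f:J\to\N$ which tend to infinity, with the reverse of the usual order. They form a filtered poset. For an object $M$ with an endomorphism $x$, put
\[ c_J(M)=\colim_f\prod_JM, \]
where the transition map for $f'\leq f$ is $\prod_jx^{f(j)-f'(j)}$. There is a natural map $\bigoplus_JM\to c_J(M)$.

On $\Z[x]$-modules the functor $c_J$ is exact. If $M$ is complete and $x$-torsionfree, then $c_J(M)$ is the module of null sequences, which is the completion of $\bigoplus_JM$. Every derived complete module has a two-term resolution by such modules. So for every derived complete $M$, the module $c_J(M)$ is derived complete, and $x$ is invertible on the kernel and the cokernel of $\bigoplus_JM\to c_J(M)$.

Applying this to the homotopy groups of $X^{h\T}$, we find that $F=c_\N(\mathbf 1)$. The product $\prod_\N\mathbf 1$ is corepresented by $\bigoplus_\N e$, so
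\[ F\otimes F=\colim_{f,g}\prod_{\N\times\N}\mathbf 1. \]
The functions $f(i)+g(j)$ are cofinal among all functions $k$ on $\N\times\N$ which tend to infinity. Indeed, we may take $f(i)=\lfloor\frac12\min_jk(i,j)\rfloor$, and define $g$ symmetrically. Hence
\[ \pi_d(F\otimes F)(X)=c_{\N\times\N}(\pi_dX^{h\T}), \]
which is derived complete.
\end{proof}

\begin{proposition}\label{idempotent}
The functor $T$ is an idempotent algebra in $\cS$.
\end{proposition}
\begin{proof}
The algebra $\mathbf 1[\Delta^{-1}]$ is idempotent and agrees with $T$ modulo $u$. So $T\to T\otimes T$ is an equivalence modulo $u$, and it suffices to show that
\[ T\otimes T=(\widehat N\otimes\widehat N)[t^{-1}] \]
is $u$-complete.

The object $\widehat N$ lies in the thick subcategory generated by $F$, so $\widehat N\otimes\widehat N$ is $x$-complete by Lemma~\ref{solid}. Its reduction modulo $t$ is $N/t\otimes_A\bigotimes_\chi N_\chi$, which takes bounded below values by Construction~\ref{lattice}. We conclude by Lemma~\ref{complete}.
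\end{proof}

\end{document}
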